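# Deciding the Brauer–Manin obstruction using central simple algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that on any fixed family of smooth projective rationally connected varieties over $\mathbb Q$, the Brauer–Manin obstruction can be decided in randomized polynomial time, given an oracle for factoring integers. No unproved hypothesis is used. The main step is to make the vanishing of a Galois cohomology class of degree 3 explicit. We reduce this step to trivializing central simple algebras of bounded degree over a fixed cyclotomic field.

Within the same time bound we decide whether a norm equation of bounded degree is solvable, and whether two tensors, forms or algebras of a fixed size are isomorphic over $\mathbb Q$. We also compute Cassels–Tate pairings.

## 1. Introduction

A basic task of arithmetic geometry is to decide whether a variety over $\mathbb Q$ has a rational point. For the conic $ax^2+by^2+cz^2=0$ this is easy once $abc$ has been factored. By the Hasse principle it is enough to check some signs and Legendre symbols. For cubic surfaces local tests do not suffice. The surface
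$$5x^3+9y^3+10z^3+12t^3=0$$
of Cassels and Guy has points over all completions of $\mathbb Q$, but no rational point.

Manin explained such examples by means of the Brauer group. For a smooth projective variety $X$ and a subgroup $B\subseteq\operatorname{Br}X$, put
$$X(\mathbb A)^B=\Big\{(x_v)\in\prod_vX(\mathbb Q_v)\ \Big|\ \sum_v\operatorname{inv}_v\alpha(x_v)=0\ \text{ for all }\alpha\in B\Big\}.$$
This set contains $X(\mathbb Q)$. If $X(\mathbb A)^{\operatorname{Br}}$ is empty, one speaks of a *Brauer–Manin obstruction*. Colliot-Thélène has conjectured that a rationally connected variety with no such obstruction has a rational point, see [CS]. This is known, for instance, for Châtelet surfaces [CSS] and for compactified torsors under connected linear groups [San, Bor].

It is therefore natural to ask how hard the obstruction is to compute. Kresch and Tschinkel proved that it is computable for del Pezzo surfaces and many other varieties [KT1, KT2]. At one point their procedure has to write a 3-cocycle as a coboundary. Following Bright and Swinnerton-Dyer [BSD], this is done with $S$-units of a splitting field of the Picard group. That field depends on the input, and its discriminant can be exponential in the input length. No classical polynomial-time algorithm for its class group and units is known, even when factoring is free. The difficulty cannot be removed by a general formula: Uematsu showed that already diagonal cubic surfaces have no uniform generator of the Brauer group [Uem].

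There are methods adapted to particular surfaces [CKS, EJ], and the situation is similar for related problems. Solvability of cyclic norm equations is a local question, but general norm equations are treated with $S$-units [Sim1]. The Cassels–Tate pairing on 2-Selmer groups of elliptic curves can be computed by solving conics over the ground field, by work of Donnelly and Fisher [Fis]. On 3-Selmer groups, the method of [FN] solves norm equations over the field of a 3-torsion point. Equivalence of tensors over $\mathbb Q$ is decidable [Sar], and the complexity of the integral problem has recently been determined for the format $2\times2\times2$ [GQSS]. To our knowledge, a polynomial bound with a factoring oracle was not known for the obstruction on general cubic surfaces, nor for general norm equations of bounded degree.

Here we prove such a bound for **every fixed family of smooth projective rationally connected varieties** (Theorem 4.4), with transcendental classes included. For torsors under linear algebraic groups this decides the existence of a rational point (Theorem 5.2). The oracle is unlikely to be dispensable. Under GRH, deciding the solvability of conics is already as hard as quadratic residuosity [Rón].

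The method is as follows. The obstruction to writing down a Brauer class on the whole family is a class of degree 3 on the parameter space. After a reduction to prime order $p$, the norm residue theorem expresses this class as a sum of symbols $(a,b,c)$. Their entries are fixed functions of the parameters, with values in $\mathbb Q(\zeta_p)$. In this way the field depending on the input disappears from the problem. For given parameters, we certify the vanishing of each symbol by trivializing two central simple algebras over $\mathbb Q(\zeta_p)$. The certificates are rational points of a second fixed variety, and over that variety the Brauer class does have a uniform formula. It remains to evaluate the formula at the bad places.

Our algorithms decide existence; they do not find rational points. Each family has its own algorithm, which contains a finite amount of data depending only on the family. We do not estimate the size of these data, and we make no claim of practicality.

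### Notation and terminology

An algorithm is *fast* if it uses random bits and an oracle for factoring integers, runs in time polynomial in the input length, and returns either a correct answer or, with probability at most $1/2$, the message `failed`. By repetition it becomes an algorithm that is always correct and has expected polynomial running time. Polynomials over finite fields can be factored by a fast algorithm. *Bounded* means bounded independently of the input.

A *variety* is a reduced separated scheme of finite type over $\mathbb Q$, not necessarily connected. Fibre products are given their reduced structure. Cohomology is étale cohomology. A class in $H^n(S,\mu_m)$ is *constant* if it comes from $H^n(\mathbb Q,\mu_m)$. Its pullback to a point $s$ is written $d(s)$, where $d$ is the class.

## 2. Preliminaries

We set up the language of families and collect the published results that we use.

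### 2.1. Families

All varieties and morphisms between them are fixed, unless they are described as fibres over an input. An input is a rational point of a variety, given by its coordinates in one of finitely many affine charts. A fixed morphism can be evaluated in polynomial time. The rational points in a fibre of a fixed quasi-finite morphism can be listed in polynomial time, by elimination in bounded size and factoring over $\mathbb Q$.

**Definition 2.1.** A morphism of varieties $Z\to S$ is *tractable* if there is a fast algorithm which, for every $s\in S(\mathbb Q)$, finds a point of $Z(\mathbb Q)$ over $s$.

A *stratification* of $S$ is a finite partition into smooth, connected, affine, locally closed subvarieties $S_i$. Every variety has one.

**Lemma 2.2.** *Tractable morphisms are closed under composition, base change and fibre products. If $S$ is partitioned into finitely many locally closed subvarieties $S_i$ and each $Z_i\to S_i$ is tractable, then so is $\coprod Z_i\to S$.*

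*Proof.* Run the given algorithms one after another. Membership in $S_i$ is tested by evaluating fixed polynomials. ∎

In particular, the source of a tractable morphism may be replaced by the disjoint union of its strata.

### 2.2. Symbols and central simple algebras

Let $p$ be a fixed prime and $k=\mathbb Q(\zeta_p)$. Over $k$ we use $\zeta_p$ to identify all tensor powers of $\mu_p$ with $\mu_p$. For units $a_1,\dots,a_n$ of a $k$-algebra, the *symbol* $(a_1,\dots,a_n)\in H^n(-,\mu_p)$ is the cup product of their Kummer classes. It is multilinear and antisymmetric.

Over a field $E\supseteq k$ we have $H^2(E,\mu_p)=\operatorname{Br}(E)[p]$, and $(a,b)$ is the class of a cyclic algebra $A(a,b)$ of degree $p$. We use the following standard facts [GS].

- One has $(-c,c)=0$.
- One has $(u,v)=0$ if and only if $v$ is a norm from $E(\sqrt[p]u)$.
- Every Brauer class split by $E(\sqrt[p]u)$ has the form $(u,v)$.

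**Theorem 2.3 (norm residue theorem).** *For every field $E\supseteq k$, the group $H^3(E,\mu_p)$ is generated by symbols.*

*Proof.* See [Voe]. ∎

**Lemma 2.4.** *The restriction $H^3(\mathbb Q,\mu_m)\to H^3(\mathbb R,\mu_m)$ is an isomorphism.*

*Proof.* See [Mil], Theorem I.4.10(c). ∎

**Theorem 2.5 (Ivanyos, Rónyai, Schicho).** *Fix a number field $k$ and an integer $n$. There is a fast algorithm which, given the structure constants of a $k$-algebra $A\cong M_n(k)$, finds an isomorphism $A\to M_n(k)$.*

*Proof.* See [IRS]. The algorithm there is deterministic, with oracles for factoring integers and polynomials over finite fields. ∎

The link between cyclic algebras and norm equations is classical. In [Píl], Chapter 6, it serves to trivialize algebras by solving norm equations. We need it in the opposite direction.

**Lemma 2.6.** *There is a fast algorithm which, given $u,\varepsilon\in k^*$ with $u\notin k^{*p}$ and $(u,\varepsilon)=0$, finds $x\in L=k(\sqrt[p]u)$ with $N_{L/k}(x)=\varepsilon$.*

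*Proof.* The algebra $A(u,\varepsilon)$ is generated by $L$ and an element $j$ with $j^p=\varepsilon$. Conjugation by $j$ induces a generator $\sigma$ of $\operatorname{Gal}(L/k)$. By Theorem 2.5 we identify the algebra with $\operatorname{End}(k^p)$. Then $k^p$ is a one-dimensional vector space over $L$. Take a nonzero vector $e$ and solve the linear equation $je=xe$ for $x\in L$. We get $\varepsilon e=j^pe=N_{L/k}(x)e$. ∎

### 2.3. Questions over local fields

**Lemma 2.7.** *Fix a first-order formula $\varphi(a_1,\dots,a_n)$ in the language of rings with a predicate for the valuation ring. Given a prime $\ell$ and $a\in\mathbb Q^n$, one can decide in time polynomial in $\log\ell$ and the length of $a$ whether $\varphi(a)$ holds in $\mathbb Q_\ell$. The analogous statement holds for $\mathbb R$.*

*Proof.* By the theorem of Pas [Pas], there are $\ell_0$ and integer polynomials $f_i$ with the following property. For $\ell>\ell_0$, the formula $\varphi(a)$ is equivalent in $\mathbb Q_\ell$ to a fixed Boolean combination of

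- equations $f_i(a)=0$,
- Presburger formulas in the valuations of the $f_i(a)$,
- ring formulas over $\mathbb F_\ell$ in the leading $\ell$-adic digits of the $f_i(a)$.

A fixed Presburger formula is equivalent to a Boolean combination of linear inequalities and congruences. By Kiefe's theorem [Kie], a fixed ring formula is equivalent, over finite fields, to a Boolean combination of statements that certain polynomials in one variable $t$ have a root. Their coefficients are fixed polynomials in the parameters. Each such statement is tested by a gcd with $t^\ell-t$.

For each of the finitely many $\ell\le\ell_0$, Macintyre's theorem [Mac] reduces $\varphi$ to testing whether fixed polynomials in $a$ vanish or are $e$-th powers in $\mathbb Q_\ell$, for fixed exponents $e$. Over $\mathbb R$, Tarski's theorem reduces it to sign tests. ∎

## 3. Trivializing classes of degree 3

By Lemma 2.4, a class of degree 3 over $\mathbb Q$ vanishes as soon as it vanishes over $\mathbb R$. In this section we find an explicit reason for the vanishing, first for symbols and then in general.

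### 3.1. Changing the slots of a cyclic algebra

Suppose that $L=k(\sqrt[p]u)$ is a field of degree $p$ over $k$ that splits $(a,b)$. We want $v$ with $(a,b)=(u,v)$. The usual construction requires an auxiliary prime in a given ray class. To avoid hypotheses on the distribution of primes, we obtain the auxiliary primes from ambiguous ideal classes. For quadratic fields this idea goes back to Gauss. It is used in [BS], and in Simon's algorithm for quaternary quadratic forms [Sim2].

Let $\sigma$ generate $\operatorname{Gal}(L/k)$, and let $d_L$ be the absolute value of the discriminant of $L$. Let $\Sigma$ be a finite set of places of $k$. We assume that it contains the infinite places, the places over $p$, the places where one of $a,b,u$ is not a unit, and a fixed set of primes generating the class group of $k$. We write

- $U_\Sigma$ for the group of $\Sigma$-units of $k$,
- $N_\Sigma\subseteq U_\Sigma/U_\Sigma^p$ for the subgroup of classes $\varepsilon$ with $(u,\varepsilon)_{\mathfrak p}=0$ for all $\mathfrak p\in\Sigma$,
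- $C_\Sigma$ for the class group of $L$ modulo the primes over $\Sigma$.

In equations between ideals we ignore the primes over $\Sigma$.

Let $\varepsilon\in U_\Sigma$ represent an element of $N_\Sigma$. Then $(u,\varepsilon)$ vanishes at all places, so $\varepsilon=N_{L/k}(x)$ for some $x$. The ideal $(x)$ has trivial norm. Its exponent is therefore zero at each inert prime, and its exponents over each split prime add up to zero. Taking partial sums of these exponents, we get an ideal $\mathfrak a$ with
$$(x)=\mathfrak a^{1-\sigma}.\tag{1}$$

**Lemma 3.1.**

1. *The rule $\varepsilon\mapsto[\mathfrak a]$ defines a surjective homomorphism $N_\Sigma\to C_\Sigma^\sigma$.*
2. *If $C_\Sigma^\sigma$ is trivial, there is $v\in U_\Sigma$ with $(a,b)=(u,v)$.*

*Proof.* (1) By Hilbert's Theorem 90, $x$ is unique up to a factor $y^{1-\sigma}$. Hence $\mathfrak a$ is unique up to principal ideals and $\sigma$-invariant ideals. Since $L/k$ is unramified outside $\Sigma$, invariant ideals come from $k$. They are trivial in $C_\Sigma$ because $\Sigma$ generates the class group of $k$. If $\varepsilon=\eta^p$ with $\eta\in U_\Sigma$, we may take $x=\eta$ and $\mathfrak a=(1)$. So the map is well defined. It is multiplicative, and its values are invariant by (1).

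Conversely, if the class of $\mathfrak a$ is invariant, then $\mathfrak a^{1-\sigma}=(x)$ for some $x$. The norm of $x$ is a $\Sigma$-unit, and it is mapped to $[\mathfrak a]$.

(2) Write $(a,b)=(u,v_0)$ with $v_0\in k^*$. Outside $\Sigma$ this class vanishes locally, so $v_0$ is a local norm there. Thus $(v_0)=N_{L/k}(\mathfrak b)$ for an ideal $\mathfrak b$. By assumption $1-\sigma$ is injective on the finite group $C_\Sigma$, hence surjective. So $\mathfrak b=(y)\mathfrak c^{1-\sigma}$ for some $y$ and $\mathfrak c$, and we take $v=v_0/N_{L/k}(y)$. ∎

> **Algorithm:** `FindSecondSlot`
> **Input:** $a,b,u\in k^*$ such that $u\notin k^{*p}$ and $L=k(\sqrt[p]u)$ splits $(a,b)$.
> **Output:** $v\in k^*$ with $(a,b)=(u,v)$.
>
> 1. Let $\Sigma$ be the smallest set of places satisfying the assumptions above.
> 2. By linear algebra over $\mathbb F_p$, look for $v\in U_\Sigma/U_\Sigma^p$ with $(u,v)_{\mathfrak p}=(a,b)_{\mathfrak p}$ for all $\mathfrak p\in\Sigma$. If there is one, return it.
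> 3. Choose $\varepsilon\in N_\Sigma$ uniformly at random. Find $x$ by Lemma 2.6, and compute $\mathfrak a$ as in (1).
> 4. By lattice reduction, find an integral ideal $\mathfrak a'$ of norm $O(\sqrt{d_L})$ in the class of $\mathfrak a$.
> 5. Add to $\Sigma$ the primes below the prime factors of $\mathfrak a'$, and go to step 2.

**Proposition 3.2.** *Stopped after a suitable polynomial number of rounds, `FindSecondSlot` is a fast algorithm.*

*Proof.* An element returned in step 2 is correct. Indeed, both symbols vanish outside $\Sigma$, and Brauer classes of $k$ are determined locally.

If step 2 does not succeed, then $C_\Sigma^\sigma$ is nontrivial by Lemma 3.1(2). By Lemma 3.1(1), the class of $\mathfrak a$ is uniformly distributed in this group. So it is nontrivial with probability at least $1/2$, and in that case step 5 at least halves $|C_\Sigma|$. The class number of $L$ is $d_L^{O(1)}$, and $\log d_L$ is linear in the input length. Hence $O(\log d_L)$ rounds suffice with probability at least $3/4$.

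Each round adds primes whose norms have total length $O(\log d_L)$. So $\Sigma$ keeps polynomial length throughout.

It remains to check that a round is fast. Since $k$ is fixed, a principal ideal $\mathfrak c$ of $k$ has a generator of size $O(N(\mathfrak c)^{1/[k:\mathbb Q]})$. It is found by enumerating the boundedly many elements of $\mathfrak c$ of that size. Multiplying each prime of $\Sigma$ by one of finitely many fixed ideals, we thus obtain generators of $U_\Sigma$ of polynomial length. We represent $\varepsilon$ and $v$ as products of these with exponents below $p$. Local symbols are given by the tame formula, and over $p$ and $\infty$ by fixed tables. The ring of integers of $L$ and the prime factors of its ideals are computed with the oracle. We repeat the subroutines often enough to make their total failure probability at most $1/4$. ∎

**Example 3.3.** Let $p=2$, $a=b=-1$ and $u=-14$, so that $\Sigma=\{\infty,2,7\}$. The real place forces $v<0$. But $(-14,v)$ is ramified at $7$ for each of $v=-1,-2,-7,-14$, so step 2 fails. For $\varepsilon=2$ we may take $x=(2+\sqrt{-14})/3$, and $\mathfrak a$ is a prime over $3$. After $3$ has been added to $\Sigma$, step 2 finds $(-1,-1)=(-14,-3)$.

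### 3.2. Symbols of length 3

If $(a,b)$ can be written as $(-c,v)$, then $(a,b,c)$ vanishes because $(-c,c)=0$. In general we first split $c$ into two factors for which this is possible.

> **Algorithm:** `TrivializeSymbol`
> **Input:** $a,b,c\in k^*$, with $c>0$ if $p=2$.
> **Output:** $c_1,c_2,v_1,v_2\in k^*$ with $c=c_1c_2$, and isomorphisms
> $$\iota_i\colon A(a,b)\otimes A(v_i,-c_i)\to M_{p^2}(k),\qquad i=1,2.$$
>
> 1. Let $R$ be the set of primes of $k$ that divide $p$ or at which $a$ or $b$ is not a unit.
> 2. Write $c=c_1c_2$ so that neither $-c_1$ nor $-c_2$ is a $p$-th power in $k_{\mathfrak p}$ for any $\mathfrak p\in R$. If $p=2$, take $c_1,c_2>0$.
> 3. Put $v_i:=$ `FindSecondSlot`$(a,b,-c_i)$.
> 4. Find $\iota_i$ by Theorem 2.5.

Step 2 is done with the Chinese remainder theorem. For odd $p$ we prescribe $\operatorname{ord}_{\mathfrak p}c_1\in\{1,2\}$, not congruent to $\operatorname{ord}_{\mathfrak p}c$ modulo $p$. For $p=2$ we prescribe $\operatorname{ord}_\ell c_1=1$ if $\operatorname{ord}_\ell c$ is even. Otherwise we take $c_1$ to be a unit at $\ell$ with $-c_1$ not a square in $\mathbb Q_\ell$.

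The field $k(\sqrt[p]{-c_i})$ then has local degree $p$ at every place where $(a,b)$ can be ramified. This includes the real place when $p=2$. So the field splits $(a,b)$, and step 3 is legitimate. The algebra in step 4 has class $(a,b)-(-c_i,v_i)=0$. Hence the algorithm is fast.

We now view its output as a point of a variety. Let $B=R_{k/\mathbb Q}\mathbb G_m^3$ be the Weil restriction. For a field $E\supseteq\mathbb Q$, a point of $B(E)$ is a triple of units of $E\otimes k$.

**Proposition 3.4.** *There is a tractable morphism $Z\to B$ with the following property. If $E$ is a field and $(a,b,c)\in B(E)$ is the image of a point of $Z(E)$, then the symbol $(a,b,c)\in H^3(E\otimes k,\mu_p)$ is zero for odd $p$, and is $0$ or $(-1,-1,-1)$ for $p=2$.*

*Proof.* Consider the affine $k$-scheme of tuples $(a,b,c_1,c_2,v_1,v_2,\iota_1,\iota_2)$. Here the first six entries are invertible, and $\iota_i$ is the matrix of an algebra isomorphism $A(a,b)\otimes A(v_i,-c_i)\to M_{p^2}$. Let $Z^+$ be its Weil restriction to $\mathbb Q$, mapped to $B$ by $(a,b,c_1c_2)$.

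At a point of $Z^+(E)$ we have $(a,b)=(-c_i,v_i)$ over each field factor of $E\otimes k$. Therefore
$$(a,b,c_1c_2)=(-c_1,v_1,c_1)+(-c_2,v_2,c_2)=0 .$$
For odd $p$, `TrivializeSymbol` shows that $Z^+\to B$ is tractable, and we take $Z=Z^+$.

Let $p=2$. For signs $e=(e_1,e_2,e_3)\in\{\pm1\}^3$, multilinearity and symmetry give
$$(a,b,c)=(a,b,e_3c)+(a,e_3,e_2b)+(e_2,e_3,e_1a)+(e_1,e_2,e_3).$$
The first three triples on the right define three morphisms $B\to B$. Let $Z_e$ be the fibre product over $B$ of the three pullbacks of $Z^+$. At points of $Z_e$, the symbol $(a,b,c)$ equals $(e_1,e_2,e_3)$, which is $0$ or $(-1,-1,-1)$.

Put $Z=\coprod_eZ_e$. Given rational $a,b,c$, let $e$ be their signs. Then the three triples have positive last entries, and `TrivializeSymbol` finds a point of $Z_e$. ∎

### 3.3. Arbitrary classes

**Theorem 3.5.** *Let $S$ be a variety, $m\ge1$ and $d\in H^3(S,\mu_m)$. There is a tractable morphism $Z\to S$ such that the pullback of $d$ is constant on each connected component of $Z$.*

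*Proof.* Let first $m=p$ be prime. By Noetherian induction and Lemma 2.2, we may assume that $S$ is integral and replace it by a dense open subset. Let $F$ be its function field.

By Theorem 2.3, the restriction of $d$ to $F\otimes k$ is a sum of symbols. Étale cohomology commutes with filtered limits of affine schemes. So after shrinking $S$ we have
$$d|_{S_k}=\sum_{i=1}^r(a_i,b_i,c_i)\quad\text{in }H^3(S_k,\mu_p),$$
where $a_i,b_i,c_i$ are units on $S_k=S\times\operatorname{Spec}k$. These triples define $r$ morphisms $S\to B$. Let $Z'\to S$ be the fibre product of the $r$ pullbacks of the morphism in Proposition 3.4. It is tractable by Lemma 2.2.

Let $z$ be any point of the scheme $Z'$, with residue field $E$. If $p=2$, then $k=\mathbb Q$, and $d(z)$ is a multiple of $(-1,-1,-1)$. If $p$ is odd, then $d(z)$ vanishes over $E\otimes k$. Corestriction gives $(p-1)d(z)=0$, and so $d(z)=0$. In both cases $d(z)$ comes from $\mathbb Q$.

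A class that is constant at the generic point of an integral variety is constant on a dense open subset. By Noetherian induction, $Z'$ therefore has a stratification with $d$ constant on each stratum. We take $Z$ to be the disjoint union of the strata.

For general $m$ we use induction, the case $m=1$ being trivial. Write $m=pm'$ and consider
$$1\to\mu_{m'}\to\mu_m\to\mu_p\to1 .$$
Let $\bar d$ be the image of $d$ in $H^3(S,\mu_p)$. We have a tractable morphism $Z_1\to S$ such that on each connected component $C$ of $Z_1$, the class $\bar d$ is the pullback of some $\gamma_C\in H^3(\mathbb Q,\mu_p)$.

If $C$ has a rational point $z$, then $d(z)$ lifts $\gamma_C$ to $H^3(\mathbb Q,\mu_m)$. So we may discard the components for which $\gamma_C$ has no such lift, and the morphism stays tractable. On each remaining component choose a lift $\tilde\gamma_C$. Then $d|_C-\tilde\gamma_C$ comes from a class in $H^3(C,\mu_{m'})$. We apply the induction hypothesis to this class and compose the morphisms. ∎

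## 4. The Brauer–Manin obstruction

Throughout this section, $f\colon X\to S$ is a fixed smooth projective morphism of varieties with geometrically connected fibres. We first construct the Brauer classes of a fibre and then evaluate them.

### 4.1. Constructing the Brauer classes

**Proposition 4.1.** *Suppose that $H^1(X_{\bar s},\mathbb Z/m)=0$ for all geometric points $\bar s$ of $S$. Then there are an affine variety $Z\to S$, an Azumaya algebra $\mathcal A$ on $X_Z$ whose class is killed by $m$, an integer $r$, and a fast algorithm with the following property.*

*Given $s\in S(\mathbb Q)$ with $X_s(\mathbb R)\ne\emptyset$, the algorithm returns points $z_1,\dots,z_r\in Z(\mathbb Q)$ over $s$ such that every element of $\operatorname{Br}(X_s)[m]$ differs from one of the classes $[\mathcal A_{z_i}]$ by a constant class.*

*Proof.* By smooth and proper base change, the sheaves $R^jf_*\mu_m$ are finite and locally constant, and their formation commutes with base change. We have $f_*\mu_m=\mu_m$ and $R^1f_*\mu_m=0$. For every variety $T$ over $S$, the Leray spectral sequence thus gives an exact sequence
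$$H^2(T,\mu_m)\to H^2(X_T,\mu_m)\to H^0(T,R^2f_*\mu_m)\xrightarrow{\ \partial\ }H^3(T,\mu_m)\to H^3(X_T,\mu_m),\tag{2}$$
which is functorial in $T$.

Let $S'\to S$ be the finite étale scheme representing $R^2f_*\mu_m$, and let $r$ bound its degree. Let $\beta\in H^0(S',R^2f_*\mu_m)$ be the tautological section, and put $d=\partial\beta$. By Theorem 3.5 there is a tractable morphism $Z'\to S'$ with $d$ constant on each component. After stratifying, we may assume that $Z'$ is smooth and affine.

Let $Z$ be the union of the components on which $d$ vanishes. By (2), the pullback of $\beta$ to $Z$ lifts to a class $\alpha\in H^2(X_Z,\mu_m)$. The variety $X_Z$ is quasi-projective. So by Gabber's theorem ([CS], Chapter 4) the image of $\alpha$ in $H^2(X_Z,\mathbb G_m)$ is the class of an Azumaya algebra $\mathcal A$.

Given $s$, we list the rational points $s'_i$ of $S'$ over $s$, and find a point $z_i\in Z'(\mathbb Q)$ over each of them. The list is not empty, since it contains the zero class. We pad it to length $r$ by repetition.

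We claim that $z_i\in Z$. By (2) for $T=s'_i$, the class $d(s'_i)$ vanishes on $X_s$. Pulling it back to a real point of $X_s$, we see that it vanishes over $\mathbb R$. By Lemma 2.4 it is zero. As $d$ is constant on the component of $z_i$, it vanishes on that component.

Finally, by the Kummer sequence every element of $\operatorname{Br}(X_s)[m]$ comes from a class $\xi\in H^2(X_s,\mu_m)$. The image of $\xi$ in $H^0(s,R^2f_*\mu_m)$ is one of the points $s'_i$. By (2), the difference $\xi-\alpha|_{X_{z_i}}$ comes from $H^2(\mathbb Q,\mu_m)$. ∎

### 4.2. Evaluating the Brauer classes

**Proposition 4.2.** *Let $\mathcal A_1,\dots,\mathcal A_r$ be Azumaya algebras on $X$ whose classes are killed by $m$. There is a fast algorithm which, given $s\in S(\mathbb Q)$, computes the set*
$$E(s)=\Big\{\Big(\sum_v\operatorname{inv}_v\mathcal A_i(x_v)\Big)_{i=1}^r\ \Big|\ (x_v)\in\prod_vX_s(\mathbb Q_v)\Big\}\subseteq\big(\tfrac1m\mathbb Z/\mathbb Z\big)^r .$$

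*Proof.* Let $E_v$ be the set of vectors $(\operatorname{inv}_v\mathcal A_i(x))_i$ with $x\in X_s(\mathbb Q_v)$. We may assume that $S$ is affine. Then $f$ and the $\mathcal A_i$ extend over a finitely generated ring $R$ with $\operatorname{Spec}(R\otimes\mathbb Q)=S$. We can arrange that $f$ stays smooth and projective with geometrically connected fibres.

By the Lang–Weil estimate there is $\ell_1$ such that every fibre over an $\mathbb F_\ell$-point of $\operatorname{Spec}R$, with $\ell>\ell_1$, has an $\mathbb F_\ell$-point. Evaluate fixed generators of $R$ at $s$ and factor their denominators. Call a place *bad* if it divides one of the denominators, is a prime at most $\ell_1$, or is infinite. There are polynomially many bad places.

At any other prime $\ell$, the variety $X_s$ has a smooth projective model over $\mathbb Z_\ell$ to which the algebras extend. It has a $\mathbb Z_\ell$-point by Hensel's lemma. All its $\mathbb Q_\ell$-points are integral, and $\operatorname{Br}\mathbb Z_\ell=0$. Hence $E_\ell=\{0\}$.

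Let $\ell$ be a bad prime. Find a monic $g\in\mathbb Z[t]$ of degree $m$ that is irreducible modulo $\ell$, and the remainder $h$ of $t^\ell$ modulo $(\ell,g)$. The field $K=\mathbb Q_\ell[t]/(g)$ is unramified of degree $m$. Its Frobenius automorphism sends $t$ to the unique root of $g$ that is congruent to $h$ modulo $\ell$. The cyclic algebra $D_j=(K,\mathrm{Frob},\ell^j)$ has invariant $j/m$. So $(j_1/m,\dots,j_r/m)$ lies in $E_\ell$ if and only if

> there is $x\in X_s(\mathbb Q_\ell)$ such that $\mathcal A_i(x)\otimes D_{j_i}^{\mathrm{op}}$ is a full matrix algebra for all $i$.

Cover $X$ by finitely many affine open sets on which the $\mathcal A_i$ are free modules. The displayed condition then becomes a fixed first-order formula for each $(j_1,\dots,j_r)\in\{0,\dots,m-1\}^r$. Its parameters are $\ell$, the coordinates of $s$, and the coefficients of $g$ and $h$. We decide it by Lemma 2.7. The set $E_\infty$ is computed in the same way, with $\mathbb R$ and Hamilton's quaternions in place of the $D_j$.

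Now $E(s)$ is the sum of the sets $E_v$ over the bad places. It is computed by adding one set at a time in a group of bounded order. ∎

The case $r=0$ decides whether $X_s$ has points over all completions.

### 4.3. The algorithm

Keep the notation of Proposition 4.1. Let $W$ be the $r$-fold fibre product of $Z$ over $S$. Let $\mathcal A_1,\dots,\mathcal A_r$ be the pullbacks of $\mathcal A$ to $X_W$ along the $r$ projections.

> **Algorithm:** `DecideObstruction`
> **Input:** $s\in S(\mathbb Q)$.
> **Output:** whether $X_s(\mathbb A)^{\operatorname{Br}(X_s)[m]}$ is empty.
>
> 1. If $X_s$ has no point over some completion, return `empty`.
> 2. Compute $w=(z_1,\dots,z_r)\in W(\mathbb Q)$ by Proposition 4.1.
> 3. Compute $E(w)$ by Proposition 4.2, applied to $X_W\to W$.
> 4. Return `nonempty` if $0\in E(w)$, and `empty` otherwise.

**Theorem 4.3.** *Suppose that $H^1(X_{\bar s},\mathbb Z/m)=0$ for all geometric fibres. Then `DecideObstruction` is correct and fast.*

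*Proof.* By the reciprocity law, constant classes impose no condition. So by Proposition 4.1 the set in question is cut out by the classes $[\mathcal A_{z_i}]$. It is nonempty exactly when $0\in E(w)$. Each step is fast. ∎

The theorem applies, for example, to smooth quartic surfaces and any fixed $m$. No Picard group has to be computed, and algebraic and transcendental classes are treated alike.

**Theorem 4.4.** *Let $X\to S$ be a smooth projective morphism of varieties whose geometric fibres are rationally connected. There is a fast algorithm which, given $s\in S(\mathbb Q)$, decides whether $X_s(\mathbb A)^{\operatorname{Br}}$ is empty.*

*Proof.* The geometric fibres are simply connected and have no nonzero holomorphic forms of positive degree ([Deb], Corollary 4.18). Thus Theorem 4.3 applies for every $m$. It suffices to find one $m$ such that, for all $s$, the group $\operatorname{Br}X_s$ is generated by its $m$-torsion and the constant classes.

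The group $\operatorname{Pic}X_{\bar s}\cong H^2(X_s(\mathbb C),\mathbb Z)$ is free of finite rank, and $\operatorname{Br}X_{\bar s}\cong H^3(X_s(\mathbb C),\mathbb Z)_{\mathrm{tors}}$ is finite ([CS], Chapter 5). The fibres have only finitely many topological types, so this rank and this order are bounded.

The Galois group acts on $\operatorname{Pic}X_{\bar s}$ through a finite group. By Minkowski's theorem its order is bounded, and this order kills $H^1(\mathbb Q,\operatorname{Pic}X_{\bar s})$. The kernel of $\operatorname{Br}X_s\to\operatorname{Br}X_{\bar s}$, taken modulo constants, embeds into that cohomology group. Hence there is $e$, independent of $s$, such that $e\alpha$ is constant for every $\alpha\in\operatorname{Br}X_s$.

Let $e\alpha$ be the image of $\delta\in\operatorname{Br}\mathbb Q$. Then $2\delta$ lies in the kernel of $\operatorname{Br}\mathbb Q\to\operatorname{Br}\mathbb R$, which is a divisible group. So $2\delta=2e\delta'$ for some $\delta'\in\operatorname{Br}\mathbb Q$, and $2e(\alpha-\delta')=0$. We take $m=2e$. ∎

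**Corollary 4.5.** *There is a fast algorithm that decides the Brauer–Manin obstruction on smooth cubic surfaces over $\mathbb Q$. If Colliot-Thélène's conjecture holds for these surfaces, it decides whether they have a rational point.*

*Proof.* Take for $S$ the variety of nonsingular cubic forms in four variables. ∎

## 5. Torsors

We now apply the results to varieties on which the role of the obstruction is understood.

### 5.1. Torsors under linear groups

The varieties arising in equivalence problems are neither projective nor connected. The next lemma takes care of this.

**Lemma 5.1.** *Let $Y\to S$ be a morphism of varieties. There are a quasi-finite morphism $S'\to S$ and a smooth projective morphism $X\to S'$ with geometrically connected fibres, with the following property. For every field $E$ and every $s\in S(E)$, the geometrically irreducible components of $Y_s$ defined over $E$ correspond bijectively to the points $s'\in S'(E)$ over $s$. The component belonging to $s'$ is birational to $X_{s'}$ over $E$.*

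*Proof.* By Noetherian induction we may assume that $S$ is integral, with function field $F$, and we may shrink it. Choose disjoint smooth dense open subsets $U_i$ of the irreducible components of the generic fibre. Let $F_i$ be the algebraic closure of $F$ in the function field of $U_i$. Then $U_i$ is a geometrically irreducible variety over $F_i$. Taking $U_i$ affine, we get a smooth projective compactification $X_i$ by Hironaka's theorem.

After shrinking $S$, the fields $F_i$ extend to finite étale covers $S_i\to S$. The $X_i$ extend to smooth projective families over $S_i$ with geometrically connected fibres. We can also arrange that $U_i$ is fibrewise dense in $X_i$, and that $\coprod U_i$ is fibrewise dense in $Y$. Put $S'=\coprod S_i$ and $X=\coprod X_i$. ∎

**Theorem 5.2.** *Let $Y\to S$ be a morphism of varieties. Suppose that for every field $E$ and every $s\in S(E)$, the fibre $Y_s$ is empty or a torsor under a linear algebraic group over $E$. Then there is a fast algorithm which, given $s\in S(\mathbb Q)$, decides whether $Y_s$ has a rational point.*

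*Proof.* The geometric components of a fibre are disjoint, and they are rational varieties. So Theorem 4.4 applies to the family $X\to S'$ of Lemma 5.1.

A rational point of $Y_s$ lies on a single geometric component $Y^0$, which is then defined over $\mathbb Q$. Such a component is a torsor under a connected linear group. It has a rational point if and only if its smooth compactifications have a nonempty Brauer–Manin set. This is Sansuc's theorem [San], completed by Chernousov's Hasse principle for $E_8$; see also [Bor].

The last condition is the same for all smooth projective models of $Y^0$. Indeed, their Brauer groups agree and are finite modulo constants. So the Brauer–Manin set is open, and if it is nonempty, it contains a family of local points lying in any given dense open subvariety.

We therefore list the rational points $s'$ over $s$ and apply Theorem 4.4 to each $X_{s'}$. The answer is positive if and only if one of them has no obstruction. ∎

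**Corollary 5.3.** *Fix $n$. There are fast algorithms for the following problems.*

1. *Given number fields $K\subseteq L$ with $[L:\mathbb Q]\le n$ and an element $a\in K^*$, decide whether $a$ is a norm from $L$.*
2. *Fix a representation $V$ of a linear algebraic group $G$ over $\mathbb Q$. Given a number field $K$ of degree at most $n$ and vectors $v,w\in V\otimes K$, decide whether $w\in G(K)v$.*
3. *Given a number field $K$ of degree at most $n$, decide whether two tensors of a fixed format, two forms of fixed degree in a fixed number of variables, or two algebras of fixed dimension are isomorphic over $K$.*

*Proof.* The fields are given by separable polynomials of bounded degree. The coefficients of these polynomials, together with the coordinates of $a$ or of $v,w$, are the parameters. They range over a fixed variety $S$.

In (1), let $Y_s$ be defined by $N_{L/K}(x)=a$, written in coordinates over the ground field. It is a torsor under a torus. In (2), let $Y_s$ be the Weil restriction of $\{g\in G\mid gv=w\}$. It is empty or a torsor under the Weil restriction of the stabilizer of $v$. In both cases Theorem 5.2 applies. Part (3) is a special case of (2). ∎

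The discriminants of $K$ and $L$ are not assumed to be bounded, and the Hasse principle is not assumed to hold.

### 5.2. Torsors under abelian varieties

Here the first cohomology of the fibres is not zero, but a given class in it can be treated in the same way.

**Theorem 5.4.** *Fix an abelian scheme $A\to S$ over a variety, a projective $A$-torsor $f\colon X\to S$, and a class $\eta\in H^1(S,A^\vee[m])$. There is a fast algorithm which, given $s\in S(\mathbb Q)$ such that $X_s$ is everywhere locally soluble and $\eta(s)$ lies in the $m$-Selmer group of $A_s^\vee$, computes the Cassels–Tate pairing of $X_s$ with $\eta(s)$.*

*Proof.* We have $R^1f_*\mu_m\cong A^\vee[m]$. Let $d\in H^3(S,\mu_m)$ be the image of $\eta$ under the differential $E_2^{1,1}\to E_2^{3,0}$ of the Leray spectral sequence. Apply Theorem 3.5 to $d$ and stratify. Let $Z$ be the union of the components on which $d$ vanishes.

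Over $Z$, the class $\eta$ lifts to a class in $H^2(X_Z,\mu_m)$ that vanishes on the geometric fibres. We represent its image in the Brauer group by an Azumaya algebra $\mathcal A$. The class $d(s)$ vanishes on $X_s$, which has a real point. So, as in Proposition 4.1, we find a point $z\in Z(\mathbb Q)$ over $s$.

The class of $\mathcal A_z$ is algebraic, and its image in $H^1(\mathbb Q,\operatorname{Pic}X_{\bar s})$ is that of $\eta(s)$. By the homogeneous space definition of the pairing ([PS], §3), the required value is $\sum_v\operatorname{inv}_v\mathcal A_z(x_v)$ for any local points $x_v$, up to a fixed sign convention. It is computed by Proposition 4.2. ∎

For fixed $m$, pairs of $m$-coverings of an elliptic curve, given by equations of bounded degree, are parametrized by a constructible set. After stratifying it we are in the situation of the theorem. Hence the Cassels–Tate pairing on $m$-Selmer groups of elliptic curves over $\mathbb Q$ has a fast algorithm for every fixed $m$.
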